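\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb R^n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{example}[lemma]{Example}
\newtheorem{defi}[lemma]{Definition}

\title{The Gelfand problem for the Monge--Amp\`ere operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the number of convex solutions of $\det D^2u=\lambda e^{-u}$ with zero boundary values in an arbitrary bounded convex domain in $\rn$. There are exactly two when $\lambda$ is below a critical value, one at that value, and none above it. The proof treats the equation as a Minkowski problem for a weighted volume, and it also covers superlinear power and singular nonlinearities.
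\end{abstract}

\maketitle

\section{Introduction}

The equation $-\Delta v=\lambda e^v$ with zero boundary values became a model problem of nonlinear analysis through Gelfand's 1959 survey \cite{Ge}. In an interval or a disc it has two solutions when $\lambda$ is small. They approach each other as $\lambda$ grows, meet at a critical value, and disappear. One of the two is stable, and the maximum principle describes it in any domain \cite{CR}. The other is unstable. Topological methods can produce it, but they do not exclude further solutions, and further solutions do occur: Joseph--Lundgren \cite{JL} found infinitely many in balls of dimension $3\le n\le 9$. Exact counts in domains without symmetry are rare.

This paper concerns the same question for the Monge--Amp\`ere operator. Throughout, $n\ge2$ and $\Omega\subset\rn$ is a bounded open convex set, with no further assumption on its boundary.

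\medskip
\textbf{The Gelfand problem for the Monge--Amp\`ere operator.} Given $\lambda>0$, how many convex functions $u\in C(\overline\Omega)$ satisfy
\begin{equation}\label{eq gelfand}
\det D^2u=\lambda e^{-u}\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega\,?
\end{equation}

Equation \eqref{eq gelfand} is also the K\"ahler--Einstein equation with positive curvature for torus-invariant potentials. In a ball, all solutions are radial by Zhang--Wang \cite{ZW}, and the radial solutions were counted by Jacobsen--Schmitt \cite{JS}. In smooth uniformly convex domains, Zhang--Wang \cite{ZW} used degree theory to show that there are \emph{at least} two solutions below a critical value of $\lambda$, one at that value, and none above it; see also Jacobsen \cite{Ja}. We know of no earlier upper bound on the number of solutions below the critical value, except in balls and their affine images. We give the exact number in every convex domain. Write $\|u\|=\max_{\overline\Omega}|u|$.

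\begin{theorem}\label{thm gelfand}
There is $\lambda^*=\lambda^*(\Omega)\in(0,\infty)$ such that \eqref{eq gelfand} has no solution if $\lambda>\lambda^*$, exactly one if $\lambda=\lambda^*$, and exactly two if $0<\lambda<\lambda^*$. The two solutions satisfy $\underline u_\lambda<\overline u_\lambda$ in $\Omega$. As $\lambda\to0$, we have $\|\overline u_\lambda\|\to0$ and $\|\underline u_\lambda\|\to\infty$, and $\underline u_\lambda/\|\underline u_\lambda\|$ converges uniformly to the cone function whose vertex lies over the Santal\'o point of $\Omega$.
\end{theorem}

Our approach comes from the work of Huang--Xi--Zhao \cite{HXZ} on the Gaussian Minkowski problem. That problem also lacks homogeneity and can have both a small and a large solution. They solve a normalized version, in which a multiplicative constant is left free. They also show that two bodies with the same Gaussian volume and the same Gaussian surface area measure coincide, because they give equality in a Minkowski-type inequality. We apply this idea to the convex body enclosed between $\Omega$ and the graph of $-u$. The parameter $\lambda$ plays the role of the free constant, and solutions are labelled by a weighted volume of this body.

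The method is not tied to the exponential. Let $0<b\le\infty$, let $f\in C^\infty([0,b))$ be positive, and put $F(t)=\int_0^tf$. We always assume that $F(t)\to\infty$ as $t\to b$. Consider convex solutions of
\begin{equation}\label{eq main}
\det D^2u=\lambda f(-u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \|u\|<b,
\end{equation}
and the two conditions
\begin{itemize}
\item[(A)] $F^{-1/n}$ is convex on $(0,b)$, that is, $Ff'\le(1+\frac1n)f^2$;
\item[(B)] $f^{1/n}$ is strictly convex on $[0,b)$.
\end{itemize}
The weighted volume is $V(u)=\int_\Omega F(-u)\,dx$. Condition (A) alone shows that the solutions form a single curve.

\begin{theorem}[The normalized problem]\label{thm normalized}
Assume \textup{(A)}. For each $z>0$ there is exactly one pair $(\lambda(z),u_z)$, with $\lambda(z)>0$, that solves \eqref{eq main} and satisfies $V(u_z)=z$. The pair depends continuously on $z$.
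\end{theorem}

Counting solutions of \eqref{eq main} therefore means counting the points at which the function $\lambda(z)$ takes a given value. Our main result describes this function.

\begin{theorem}[The number of solutions]\label{thm count}
Assume \textup{(A)} and \textup{(B)}. If $b=\infty$, assume also that $f(t)/t^n\to\infty$ as $t\to\infty$. Then $\lambda(z)\to0$ as $z\to0$ and as $z\to\infty$, and there is $z^*>0$ such that $\lambda(z)$ is strictly increasing on $(0,z^*]$ and strictly decreasing on $[z^*,\infty)$.

Consequently, with $\lambda^*=\lambda(z^*)$, problem \eqref{eq main} has exactly two solutions if $0<\lambda<\lambda^*$, one if $\lambda=\lambda^*$, and none if $\lambda>\lambda^*$. When there are two, they are strictly ordered in $\Omega$.
\end{theorem}

The hypotheses hold for
\[
f(t)=e^t,\qquad f(t)=(1+t)^q\ \ (q>n),\qquad f(t)=(1-t)^{-q}\ \ (q\ge n+1,\ b=1).
\]
Indeed, a log-concave $f$ satisfies $Ff'\le f^2$, while in the last case $Ff'\le\frac q{q-1}f^2$. The Appendix shows that if either (A) or (B) is dropped, there may be infinitely many solutions for a single $\lambda$.

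The proof of Theorem \ref{thm count} plays two kinds of convexity against each other. Condition (A) is a property of Minkowski addition, and it makes every solution, stable or not, a minimizer of an energy at fixed volume. Condition (B) is a property of ordinary addition of functions, and it supplies competitors for that minimization. We never linearize the equation, which is why no boundary regularity is needed.

We close with a short review of the related work and of the ideas that we borrow. Concavity of weighted volumes under conditions such as (A) is due to Borell \cite{Bo} and Brascamp--Lieb \cite{BL}. It has been used to prove uniqueness for real Monge--Amp\`ere equations with a prescribed gradient image by Berman--Berndtsson \cite{BB}, Cordero-Erausquin--Klartag \cite{CK}, Klartag \cite{Kl} and Collins--Firester \cite{CF}. Our proof of the Minkowski-type inequality in Section \ref{sec inequality} is a standard transport argument, along the lines of \cite{Mc,CNV,CK}.

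For the Dirichlet problem with the homogeneous right-hand side $(-u)^q$, uniqueness was obtained by Lions \cite{Li} for $q=n$ (up to scaling) and by Tso \cite{Ts} for $q<n$; see \cite{CHX} for partial results when $q>n$. We also recall a recent preprint of Y.~Zhou that treats all $q>n$ by interpolating Legendre transforms, although we have not been able to consult it. The uniqueness statement in Theorem \ref{thm normalized} belongs to this circle of ideas. In the homogeneous case, uniqueness at fixed volume settles the matter by scaling. For \eqref{eq gelfand} it does not, and the main new step is the control of $\lambda(z)$ in Section \ref{sec count}.

The use of convexity of the nonlinearity to limit the number of solutions goes back to Ambrosetti--Prodi \cite{AP}. For the Laplacian, the Gelfand diagram is known for a class of planar domains by Bartolucci--Jevnikar \cite{BJ}. Bartolucci--Cosentino--Dutta--Thizy \cite{BCDT} recently proved uniqueness for the Lane--Emden equation in convex planar domains, also by showing that every solution is a minimizer. Our results do not apply to the Laplacian.

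\section{Preliminaries}

This section fixes notation and states the known facts that we use. General references are Figalli \cite{Fi} for the Monge--Amp\`ere equation and Schneider \cite{Sc} for convex bodies.

Let $\cC$ be the set of convex functions $u\in C(\overline\Omega)$ that vanish on $\partial\Omega$, and let $\cC_b=\{u\in\cC:\|u\|<b\}$. A nonzero $u\in\cC$ is negative in $\Omega$. Its sublevel sets are convex and have uniformly bounded perimeter, so $\nabla u\in L^1(\Omega)$ by the coarea formula. The Monge--Amp\`ere measure of $u$ is $\cM_u(\omega)=|\partial u(\omega)|$, where $\partial u$ is the subdifferential and $|\cdot|$ is Lebesgue measure. Equation \eqref{eq main} is understood as $\cM_u=\lambda f(-u)\,dx$ with $u\in\cC_b$.

We need four facts; see \cite{Fi}.
\begin{itemize}
\item[(P1)] For each bounded Borel function $g\ge0$ there is a unique $v\in\cC$ with $\cM_v=g\,dx$.
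\item[(P2)] Let $u,v$ be convex and continuous on the closure of a bounded open convex set. If $\cM_u\ge\cM_v$ in the set and $u\le v$ on its boundary, then $u\le v$.
\item[(P3)] If $u_k\to u$ uniformly, then $\cM_{u_k}\to\cM_u$ weakly in $\Omega$.
\item[(P4)] If $g$ in (P1) is locally H\"older continuous and bounded below by a positive constant, then $v\in C^2(\Omega)$ and $D^2v>0$ (Caffarelli).
\end{itemize}
By (P4), solutions of \eqref{eq main} are classical in $\Omega$. Let $v_0\in\cC$ satisfy $\cM_{v_0}=dx$, and put $\kappa=\|v_0\|$. For each $a>0$, the set $\{v\in\cC:v\ge av_0\}$ is compact in $C(\overline\Omega)$, because its members are locally equi-Lipschitz and uniformly small near $\partial\Omega$.

Write $h_\Omega$ for the support function of $\Omega$. For $u\in\cC$, let
\[
u^*(p)=\max_{x\in\overline\Omega}\,(p\cdot x-u(x)),\qquad G_u=\partial u(\Omega).
\]
Then $h_\Omega\le u^*\le h_\Omega+\|u\|$ and $\sup|u^*-v^*|=\|u-v\|$. If $p\notin G_u$, the maximum is attained on $\partial\Omega$, so
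\begin{equation}\label{eq off G}
u^*=h_\Omega\quad\text{on }\rn\setminus G_u.
\end{equation}
If $u\le v$, then $G_v\subset G_u$. For almost every $p\in G_u$, the point $\nabla u^*(p)$ is the only $x\in\Omega$ with $p\in\partial u(x)$. Hence $\cM_u$ is the image under $\nabla u^*$ of Lebesgue measure on $G_u$.

Define the \emph{energy} of $u\in\cC$ by
\[
E(u)=\int_{\rn}(u^*-h_\Omega)\,dp\in[0,\infty].
\]
Since $(cu)^*(p)=c\,u^*(p/c)$, we have $E(cu)=c^{n+1}E(u)$ for $c>0$. The next lemma is well known, and we include the short proof.

\begin{lemma}\label{lem energy}
Let $u,v\in\cC$ with $\cM_v(\Omega)<\infty$. Then $E(v)<\infty$, and
\begin{equation}\label{eq energy}
E(u)-E(v)\ge\int_\Omega(v-u)\,d\cM_v,\qquad (n+1)E(v)=\int_\Omega(-v)\,d\cM_v.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq off G}, $E(v)\le\|v\|\,|G_v|<\infty$, and $u^*-v^*\ge0$ outside $G_v$. If $p\in\partial v(x)$, then $v^*(p)=p\cdot x-v(x)$ and $u^*(p)\ge p\cdot x-u(x)$. Thus $u^*-v^*\ge(v-u)\circ\nabla v^*$ almost everywhere on $G_v$, and integration gives the inequality. Taking $u=cv$ gives
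\[
(c^{n+1}-1)E(v)\ge(c-1)\int_\Omega(-v)\,d\cM_v.
\]
The identity follows by letting $c\to1$ from both sides.
\end{proof}

Finally, we recall the theorem of Brenier \cite{Br} and McCann \cite{Mc}. Let $\rho_0,\rho_1$ be positive integrable functions on $\Omega$ with the same integral. There is a convex function $\chi$ on $\Omega$ whose gradient pushes $\rho_0\,dx$ forward to $\rho_1\,dx$. For almost every $x\in\Omega$, one has $\nabla\chi(x)\in\Omega$ and
\begin{equation}\label{eq jacobian}
\rho_0(x)=\rho_1(\nabla\chi(x))\det D^2\chi(x).
\end{equation}
Here $D^2\chi$ is the density of the absolutely continuous part of the distributional Hessian of $\chi$. The singular part is a positive semi-definite matrix-valued measure.

\section{Weighted surface area measure and the Gelfand problem}

From now until the Appendix, condition (A) is in force. To each nonzero $u\in\cC_b$ we associate the convex body
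\[
K_u=\{(x,t)\in\overline\Omega\times\mathbb R:0\le t\le-u(x)\}.
\]
Its support function at $(p,1)$ is $u^*(p)$. Its volume with respect to the weight $f(t)$ is $V(u)=\int_\Omega F(-u)\,dx$.

\begin{defi}
The weighted surface area measure $S_{f,u}$ of $u\in\cC_b$ is the Borel measure on $\rn$ given by
\[
\int_{\rn}\phi\,dS_{f,u}=\int_\Omega\phi(\nabla u)\,f(-u)\,dx
\]
for bounded Borel functions $\phi$.
\end{defi}

The vector $(\nabla u,1)$ is an outer normal of $K_u$. So, up to a factor depending only on the normal, $S_{f,u}$ is the surface area measure of the upper boundary of $K_u$ for the weight $f(t)$. If $u$ solves \eqref{eq main}, then $\nabla u$ is a diffeomorphism of $\Omega$ onto $G_u$, and a change of variables gives
\begin{equation}\label{eq minkowski problem}
\lambda\,S_{f,u}=\mathbf 1_{G_u}\,dp.
\end{equation}
This is a Minkowski problem with a free constant $\lambda$. It differs from the one in \cite{HXZ} in that the measure is prescribed only on an unknown set $G_u$. Outside that set it is the support function that is prescribed, by \eqref{eq off G}.

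We first show that the volume controls the height. Put
\[
\omega(M)=|\Omega|\int_0^Mf(t)\Big(1-\frac tM\Big)^ndt,\qquad 0<M<b.
\]

\begin{lemma}\label{lem height}
Every nonzero $u\in\cC_b$ satisfies
\[
\omega(\|u\|)\le V(u)\le|\Omega|\,F(\|u\|).
\]
The function $\omega$ is positive and increasing, and $\omega(M)\to\infty$ as $M\to b$. If $b<\infty$, there is $c>0$ such that
\begin{equation}\label{eq singular}
f(t)\ge c\,(b-t)^{-n-1}\qquad\text{for }b/2\le t<b.
\end{equation}
\end{lemma}

\begin{proof}
Let $M=\|u\|$. By convexity, $\{u<-t\}$ contains a translate of $(1-t/M)\Omega$ for $0<t<M$. Since $V(u)=\int_0^Mf(t)\,|\{u<-t\}|\,dt$, both bounds follow. Positivity and monotonicity of $\omega$ are clear. If $b=\infty$, then $\omega(M)\ge2^{-n}|\Omega|F(M/2)\to\infty$.

Let $b<\infty$. The function $\Theta=F^{-1/n}$ is convex and tends to $0$ at $b$. Hence $\Theta(t)\le C(b-t)$ on $[b/2,b)$, and $-\Theta'(t)\ge\Theta(t)/(b-t)$. Therefore
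\[
f=-n\Theta'\Theta^{-n-1}\ge\frac{n\,\Theta^{-n}}{b-t},
\]
which gives \eqref{eq singular}. By monotone convergence, $\omega(M)\to|\Omega|\int_0^bf(t)(1-t/b)^ndt=\infty$.
\end{proof}

In particular, for each nonzero $v\in\cC$, the map $c\mapsto V(cv)$ is a continuous increasing bijection from $(0,b/\|v\|)$ onto $(0,\infty)$.

\subsection{The normalized problem and its solution}

\begin{theorem}\label{thm existence}
For each $z>0$ there are $\lambda>0$ and a solution $u$ of \eqref{eq main} with $V(u)=z$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem height}, there is $M<b$ such that $V(v)=z$ implies $\|v\|\le M$. The set $\mathcal B=\{u\in\cC:\|u\|\le M\}$ is closed and convex in $C(\overline\Omega)$. For $u\in\mathcal B$, let $Pu\in\cC$ be the solution of $\cM_{Pu}=f(-u)\,dx$. Let $a_1^n$ and $a_2^n$ be the minimum and the maximum of $f$ on $[0,M]$. By (P2), $Pu$ lies in the compact set
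\[
\mathcal K=\{v\in\cC:a_2v_0\le v\le a_1v_0\}.
\]
By compactness, (P3) and the uniqueness in (P1), the map $P$ is continuous.

For $v\in\mathcal K$, let $c(v)>0$ be the unique number with $V(c(v)v)=z$. We have $c(v)\|v\|\le M$ and $\|v\|\ge a_1\kappa$. So $c$ is bounded on $\mathcal K$, and it is continuous by uniqueness.

Thus $u\mapsto c(Pu)\,Pu$ is a continuous map of $\mathcal B$ into a compact subset of $\mathcal B$. By Schauder's theorem it has a fixed point $u$. Then $V(u)=z$, and $u$ solves \eqref{eq main} with $\lambda=c(Pu)^n$.
\end{proof}

\section{A Minkowski-type inequality}\label{sec inequality}

The following inequality takes the place of the one that \cite{HXZ} derives from Ehrhard's inequality. It compares two bodies with the same base and the same weighted volume.

\begin{theorem}\label{thm inequality}
Let $u,v\in\cC_b$ satisfy $V(u)=V(v)>0$. Then
\begin{equation}\label{eq inequality}
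\int_{\rn}(v^*-u^*)\,dS_{f,u}\ge0,
\end{equation}
with equality if and only if $u=v$.
\end{theorem}

\begin{proof}
Let $T=\nabla\chi$ be the Brenier map from $F(-u)\,dx$ to $F(-v)\,dx$. Write $\Delta\chi$ for the trace of $D^2\chi$, and $\sigma\ge0$ for the singular part of the distributional Laplacian of $\chi$. By the inequality of arithmetic and geometric means,
\[
\delta:=\Delta\chi-n(\det D^2\chi)^{1/n}\ge0.
\]

Let $\Theta=F^{-1/n}$, so that $n\Theta'/\Theta=-f/F$. By \eqref{eq jacobian} and the convexity of $\Theta$, almost everywhere in $\Omega$,
\[
n(\det D^2\chi)^{1/n}=n\,\frac{\Theta(-v(T))}{\Theta(-u)}\ge n+\frac{f(-u)}{F(-u)}\,\big(v(T)-u\big).
\]
Therefore
\begin{equation}\label{eq pointwise}
F(-u)(\Delta\chi-n)\ge F(-u)\,\delta+f(-u)\big(v(T)-u\big).
\end{equation}

For $\varepsilon>0$, the function $\eta=(F(-u)-\varepsilon)_+$ is Lipschitz and has compact support in $\Omega$. Integration by parts gives
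\[
\int_\Omega\eta\,d\sigma+\int_\Omega\eta\,(\Delta\chi-n)\,dx=\int_{\{F(-u)>\varepsilon\}}f(-u)\,\nabla u\cdot(T-x)\,dx.
\]
Let $\varepsilon\to0$. We use monotone convergence on the left. On the right we use dominated convergence, since $T$ is bounded and $\nabla u\in L^1(\Omega)$. Together with \eqref{eq pointwise}, this gives
\[
\int_\Omega F(-u)\,d\sigma+\int_\Omega F(-u)\,\delta\,dx\le\int_\Omega f(-u)\Big[\big(\nabla u\cdot T-v(T)\big)-\big(\nabla u\cdot x-u\big)\Big]dx.
\]
The first bracketed term is at most $v^*(\nabla u)$, and the second equals $u^*(\nabla u)$. Hence
\[
0\le\int_\Omega F(-u)\,d\sigma+\int_\Omega F(-u)\,\delta\,dx\le\int_{\rn}(v^*-u^*)\,dS_{f,u}.
\]

Suppose equality holds in \eqref{eq inequality}. Since $F(-u)>0$ in $\Omega$, we get $\sigma=0$ and $\delta=0$. The singular part of the Hessian is positive semi-definite with trace $\sigma$, so it vanishes. Thus the distributional Hessian of $\chi$ is $c(x)I$ for some function $c$. Given $j$, choose $i\ne j$. Then $\partial_jc=\partial_i(\partial_i\partial_j\chi)=0$, so $c$ is constant and $T(x)=cx+a$. Both measures have support $\overline\Omega$, so $c\,\overline\Omega+a=\overline\Omega$. This forces $c=1$ and $a=0$. By \eqref{eq jacobian}, $F(-u)=F(-v)$, and so $u=v$. The converse is trivial.
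\end{proof}

\section{Uniqueness of the normalized solution}

We now show that every solution, whatever the value of $\lambda$, minimizes the energy among functions of the same volume.

\begin{lemma}\label{lem minimizer}
Let $u$ solve \eqref{eq main} for some $\lambda>0$. If $v\in\cC_b$, $V(v)=V(u)$ and $v\ne u$, then $E(v)>E(u)$.
\end{lemma}

\begin{proof}
We have $E(u)<\infty$ by Lemma \ref{lem energy}. Outside $G_u$, \eqref{eq off G} gives $v^*\ge h_\Omega=u^*$. By \eqref{eq minkowski problem} and Theorem \ref{thm inequality},
\[
E(v)-E(u)\ge\int_{G_u}(v^*-u^*)\,dp=\lambda\int_{\rn}(v^*-u^*)\,dS_{f,u}>0.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm uniqueness}
Let $u_1$ and $u_2$ solve \eqref{eq main} with parameters $\lambda_1$ and $\lambda_2$. If $V(u_1)=V(u_2)$, then $u_1=u_2$ and $\lambda_1=\lambda_2$.
\end{theorem}

\begin{proof}
If $u_1\ne u_2$, Lemma \ref{lem minimizer} gives both $E(u_2)>E(u_1)$ and $E(u_1)>E(u_2)$. So $u_1=u_2$, and the equation then determines $\lambda$.
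\end{proof}

By Theorems \ref{thm existence} and \ref{thm uniqueness}, the pair $(\lambda(z),u_z)$ is well defined for every $z>0$. Every solution of \eqref{eq main} is one of these pairs.

\section{The number of solutions}\label{sec count}

In this section we remove the normalization. We first prove that $\lambda(z)$ is continuous and vanishes at both ends of $(0,\infty)$. We then show that it cannot rise again once it has stopped rising.

\subsection{$C^0$ estimate}

\begin{lemma}\label{lem C0}
Let $u$ solve \eqref{eq main}, let $M=\|u\|$, and let $0<d\le M$. Then
\begin{equation}\label{eq C0}
\frac{(M/\kappa)^n}{\max_{[0,M]}f}\le\lambda\le\frac{\big(M^2/(\kappa d)\big)^n}{\min_{[M-d,M]}f}.
\end{equation}
\end{lemma}

\begin{proof}
By (P2), $u\ge(\lambda\max_{[0,M]}f)^{1/n}v_0$. This gives the first inequality.

For the second, let $u(x_0)=-M$ and $\Omega'=x_0+\frac dM(\Omega-x_0)$. By convexity, $-M\le u\le-M+d$ on $\overline{\Omega'}$. Define $a>0$ by $a^n(M/d)^{2n}=\lambda\min_{[M-d,M]}f$, and put
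\[
v(x)=-M+d+a\,v_0\Big(x_0+\frac Md(x-x_0)\Big).
\]
Then $\cM_u\ge\cM_v$ in $\Omega'$ and $u\le v$ on $\partial\Omega'$. By (P2), $-M\le u\le v$ in $\Omega'$, so $a\kappa\le d$. This is the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm normalized}]
Only continuity remains. Let $z_k\to z>0$. By Lemma \ref{lem height}, $\|u_{z_k}\|\le M<b$ for some $M$. By \eqref{eq C0} with $d=\|u_{z_k}\|$, the numbers $\lambda(z_k)$ are bounded. By (P2), $u_{z_k}\ge av_0$ for some $a>0$.

Hence every subsequence has a further subsequence along which $(\lambda(z_k),u_{z_k})$ converges, say to $(\lambda,u)$. By (P3), $\cM_u=\lambda f(-u)\,dx$. Since $V(u)=z>0$, we have $u\ne0$, and so $\lambda>0$ by (P1). Theorem \ref{thm uniqueness} now gives $(\lambda,u)=(\lambda(z),u_z)$.
\end{proof}

\begin{lemma}\label{lem ends}
As $z\to0$, we have $\|u_z\|\to0$ and $\lambda(z)\to0$. As $z\to\infty$, we have $\|u_z\|\to b$. If $b<\infty$, or if $b=\infty$ and $f(t)/t^n\to\infty$, then also $\lambda(z)\to0$ as $z\to\infty$.
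\end{lemma}

\begin{proof}
The statements about $M=\|u_z\|$ follow from Lemma \ref{lem height}. For $\lambda(z)$ we use the upper bound in \eqref{eq C0}. As $z\to0$, the choice $d=M$ gives $\lambda(z)\le CM^n\to0$.

Let $z\to\infty$. If $b=\infty$, the choice $d=M/2$ gives $\lambda(z)\le CM^n/\min_{[M/2,M]}f\to0$. If $b<\infty$, take $d=b-M$. For $M\ge3b/4$, \eqref{eq singular} gives $\min_{[M-d,M]}f\ge c(2d)^{-n-1}$. Hence $\lambda(z)\le Cd\to0$.
\end{proof}

\subsection{Energy along the solution curve}

Put $\cE(z)=E(u_z)$. By Lemma \ref{lem minimizer},
\begin{equation}\label{eq profile}
\cE(V(v))\le E(v)\qquad\text{for every nonzero }v\in\cC_b.
\end{equation}

\begin{lemma}\label{lem upper}
If $0<\zeta<z$, then $\cE(z)-\cE(\zeta)\le\int_\zeta^z\lambda(y)\,dy$.
\end{lemma}

\begin{proof}
Fix $y>0$ and put $I(y)=\int_\Omega(-u_y)f(-u_y)\,dx>0$. By \eqref{eq energy}, $(n+1)\cE(y)=\lambda(y)I(y)$. In particular, $\cE$ is continuous.

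The function $c\mapsto V(cu_y)$ is $C^1$ near $c=1$, with derivative $I(y)$ at $c=1$. By \eqref{eq profile}, $\cE(V(cu_y))\le c^{n+1}\cE(y)$. Letting $c\downarrow1$, we find that the upper right Dini derivative of $\cE$ at $y$ is at most $(n+1)\cE(y)/I(y)=\lambda(y)$.

Thus $y\mapsto\cE(y)-\int_\zeta^y\lambda$ is continuous and has nonpositive upper right Dini derivative everywhere. It is therefore nonincreasing.
\end{proof}

The next lemma is the key step, and it is the only place where (B) is used.

\begin{lemma}\label{lem key}
Assume \textup{(B)}. Let $z,z'>0$ satisfy $\lambda(z')\ge\lambda(z)$, and suppose that $u_{z'}>u_z$ at some point of $\Omega$. Then there is no $\zeta_0\in(0,z)$ such that $\lambda\le\lambda(z)$ on $[\zeta_0,z]$.
\end{lemma}

\begin{proof}
Write $u=u_z$, $u'=u_{z'}$ and $w=(u'-u)_+$. The set $D=\{w>0\}$ is open and nonempty. For $0\le s\le1$, let
\[
u^s=u+sw=\max\{u,\,(1-s)u+su'\}.
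\]
Then $u^s\in\cC_b$. Since $u^s\ge u$, we have $\cM_{u^s}(\Omega)\le\cM_u(\Omega)<\infty$.

Put $m(s)=\int_\Omega w\,d\cM_{u^s}$. By Lemma \ref{lem energy},
\[
E(u^r)-E(u^s)\ge(s-r)\,m(s)\qquad\text{for all }r,s\in[0,1].
\]
Adding this to the same inequality with $r$ and $s$ exchanged shows that $m$ is nonincreasing, hence Riemann integrable. Summing over a partition of $[0,\tau]$ and refining the partition, we get
\begin{equation}\label{eq path}
E(u)-E(u^\tau)\ge\int_0^\tau m(s)\,ds\qquad\text{for }0<\tau<1.
\end{equation}

On $D$ we have $u^s=(1-s)u+su'$ and $u\ne u'$. The function $\det^{1/n}$ is concave on positive definite matrices. Using also $\lambda(z')\ge\lambda(z)$ and (B), we obtain on $D$, for $0<s<1$,
\begin{align*}
(\det D^2u^s)^{1/n}&\ge(1-s)\big(\lambda(z)f(-u)\big)^{1/n}+s\big(\lambda(z')f(-u')\big)^{1/n}\\
&\ge\lambda(z)^{1/n}\Big[(1-s)f(-u)^{1/n}+sf(-u')^{1/n}\Big]\\
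&>\big(\lambda(z)f(-u^s)\big)^{1/n}.
\end{align*}
Consequently
\[
m(s)>\lambda(z)\int_Dw\,f(-u^s)\,dx=-\lambda(z)\frac{d}{ds}V(u^s).
\]

Put $\zeta=V(u^\tau)$. Then $0<\zeta<z$, and $\zeta\to z$ as $\tau\to0$. By Lemma \ref{lem upper}, \eqref{eq profile} and \eqref{eq path},
\[
\int_\zeta^z\lambda(y)\,dy\ge\cE(z)-\cE(\zeta)\ge E(u)-E(u^\tau)>\lambda(z)\,(z-\zeta).
\]
So $\lambda$ exceeds $\lambda(z)$ somewhere in $[\zeta,z]$, for $\zeta$ arbitrarily close to $z$.
\end{proof}

Note that if $z'<z$, then $V(u_{z'})<V(u_z)$, and so $u_{z'}>u_z$ at some point automatically.

\subsection{The exact count}

\begin{proof}[Proof of Theorem \ref{thm count}]
We claim that
\begin{equation}\label{eq quasi}
\lambda(z_2)>\min\{\lambda(z_1),\lambda(z_3)\}\qquad\text{whenever }0<z_1<z_2<z_3.
\end{equation}
Denote the minimum on the right by $\mu$.

Suppose first that $\lambda(z_2)<\mu$. Let $z$ be the smallest number in $(z_2,z_3]$ with $\lambda(z)=\mu$. Then $\lambda\le\lambda(z)$ on $[z_2,z]$, while $z_1<z$ and $\lambda(z_1)\ge\lambda(z)$. This contradicts Lemma \ref{lem key} with $z'=z_1$. Hence $\lambda(z_2)\ge\mu$ for every triple.

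Suppose next that $\lambda(z_2)=\mu$. By the first case, $\lambda\ge\mu$ on $[z_1,z_3]$. Lemma \ref{lem key}, applied to the endpoints of an interval, shows that $\lambda$ is not constant on any interval. So $\lambda>\mu$ at some point of $[z_1,z_2)$ and at some point of $(z_2,z_3]$. These two points and $z_2$ form a triple that the first case excludes. This proves \eqref{eq quasi}.

By Theorem \ref{thm normalized} and Lemma \ref{lem ends}, $\lambda(z)$ is continuous, positive, and tends to $0$ at both ends of $(0,\infty)$. It therefore attains its maximum $\lambda^*$. By \eqref{eq quasi}, the maximum point $z^*$ is unique, and $\lambda$ is strictly increasing on $(0,z^*]$ and strictly decreasing on $[z^*,\infty)$. So each value in $(0,\lambda^*)$ is taken exactly twice. Since the solutions of \eqref{eq main} are exactly the pairs $(\lambda(z),u_z)$, this gives the count.

Finally, let $z<z^*<z'$ with $\lambda(z)=\lambda(z')$. Since $\lambda\le\lambda(z)$ on $(0,z]$, Lemma \ref{lem key} shows that $u_{z'}\le u_z$ in $\Omega$. The function $w=u_z-u_{z'}\ge0$ is not identically zero, and
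\[
a^{ij}w_{ij}=\lambda(z)\big(f(-u_z)-f(-u_{z'})\big)\le Cw,
\]
where $(a^{ij})=\int_0^1\operatorname{cof}D^2(u_{z'}+sw)\,ds$ is continuous and positive definite in $\Omega$. By the strong maximum principle, $w>0$ in $\Omega$.
\end{proof}

\subsection{The large solution of the Gelfand problem}

For $y\in\Omega$, let $c_y\in\cC$ be the function whose graph is the cone with vertex $(y,-1)$. Then
\begin{equation}\label{eq cone}
c_y^*-h_\Omega=(1-h_{\Omega-y})_+,\qquad E(c_y)=\frac{|(\Omega-y)^\circ|}{n+1},
\end{equation}
where $(\Omega-y)^\circ$ is the polar body. The function $y\mapsto|(\Omega-y)^\circ|$ is continuous and tends to $\infty$ at $\partial\Omega$. It has a unique minimum point $y_0$, the \emph{Santal\'o point} of $\Omega$; see \cite{Sc}.

\begin{proof}[Proof of Theorem \ref{thm gelfand}]
Apply Theorem \ref{thm count} with $f(t)=e^t$. For $\lambda<\lambda^*$, the solution $\overline u_\lambda$ has volume below $z^*$, and this volume tends to $0$ as $\lambda\to0$. The solution $\underline u_\lambda$ has volume above $z^*$, and this volume tends to $\infty$. By Lemma \ref{lem ends}, it remains to show that $\tilde u_z=u_z/\|u_z\|$ converges uniformly to $c_{y_0}$ as $z\to\infty$.

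If $v\in\cC$ and $M=\|v\|\ge2$, Lemma \ref{lem height} gives
\[
|\Omega|\,e^{M-2}M^{-n}\le V(v)\le|\Omega|\,e^M.
\]
Define $N_z$ by $V(N_zc_{y_0})=z$. These bounds show that $N_z/\log z\to1$ and $\|u_z\|/\log z\to1$.

Let $y_z$ be the minimum point of $u_z$. By convexity, $\tilde u_z\le c_{y_z}$. Hence, by \eqref{eq profile},
\[
E(c_{y_0})\le E(c_{y_z})\le E(\tilde u_z)\le\Big(\frac{N_z}{\|u_z\|}\Big)^{n+1}E(c_{y_0}).
\]
It follows that $y_z\to y_0$, and that the nonnegative functions $\tilde u_z^*-c_{y_z}^*$ tend to $0$ in $L^1(\rn)$. These functions are Lipschitz with a constant depending only on $\Omega$, so they tend to $0$ uniformly. By \eqref{eq cone}, $c_{y_z}^*-c_{y_0}^*\to0$ uniformly as well. Therefore $\|\tilde u_z-c_{y_0}\|=\sup|\tilde u_z^*-c_{y_0}^*|\to0$.
\end{proof}

It would be interesting to know whether the functions $u_z$ decrease pointwise in $z$ along the whole curve. Lemma \ref{lem key} gives this for $z\le z^*$, but we have not proved it for $z>z^*$.

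\section{Appendix}

We give two examples to show that the bound on the number of solutions needs both (A) and (B). In the first, (A) holds and (B) fails.

\begin{example}
Let $b=\infty$ and $f(t)=\exp\psi(\log(1+t))$, where
\[
\psi(s)=ns+\tfrac14\,s\sin\log(1+s).
\]
Then \textup{(A)} holds, and \eqref{eq main} has infinitely many solutions for every $\lambda>0$ and every $\Omega$.
\end{example}

\begin{proof}
Direct differentiation gives $|\psi'-n|\le\frac12$ and $|\psi''|\le\frac34$ for $s\ge0$. Hence
\[
(\log f)''=\frac{\psi''-\psi'}{(1+t)^2}<0,
\]
so $f$ is log-concave and (A) holds. Moreover, $f$ is increasing and $f(M)\le2^{n+1}f(M/2)$.

By \eqref{eq C0} with $d=M/2$, the ratio of $\lambda(z)$ to $M^n/f(M)$, where $M=\|u_z\|$, lies between two positive constants. As $M\to\infty$, the quantity $M^n/f(M)$ has lower limit $0$ and upper limit $\infty$. Since $\|u_z\|$ is continuous in $z$ and tends to $\infty$, the continuous function $\lambda(z)$ takes every positive value infinitely often.
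\end{proof}

In the second example, (B) holds and (A) fails. The phase plane argument is of the type used in \cite{JL}.

\begin{example}
Let $\Omega$ be the unit ball, $b=1$, and $f(t)=(1-t)^{-q}$ with $q=n-1$. Then \textup{(B)} holds, and there is $\lambda>0$ for which \eqref{eq main} has infinitely many solutions.
\end{example}

\begin{proof}
Condition (B) is clear. Let $W$ be the solution on $[0,\infty)$ of
\[
W'(r)^n=n\int_0^rs^{n-1}W(s)^{-q}\,ds,\qquad W(0)=1,\quad W'\ge0.
\]
It exists locally by the contraction principle, and globally because $W\ge1$. For each $R>0$, the function $u(x)=W(R|x|)/W(R)-1$ solves \eqref{eq main} with
\[
\lambda=\Lambda(R):=R^{2n}W(R)^{-n-q}.
\]
Different values of $R$ give different values of $u(0)$.

Put $X=rW'/W$ and $Y=rW''/W'$. Both are positive for $r>0$, and $\Lambda=X^nY$. With a dot denoting $r\,d/dr$,
\[
\dot X=X(1-X+Y),\qquad\dot Y=Y(n-qX-nY).
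\]
The only equilibrium in the open first quadrant is $(\alpha,\beta)=\big(\frac{2n}{2n-1},\frac1{2n-1}\big)$. The function
\[
H=q(X-\alpha\log X)+Y-\beta\log Y
\]
is proper on the quadrant, and $\dot H=-q(X-\alpha)^2-n(Y-\beta)^2$. So $(X,Y)\to(\alpha,\beta)$ as $r\to\infty$. The orbit is not constant, because $X\to0$ as $r\to0$.

The characteristic polynomial of the linearization at $(\alpha,\beta)$ has discriminant
\[
(\alpha-n\beta)^2-4q\alpha\beta=\frac{n^2-8n(n-1)}{(2n-1)^2}<0.
\]
The orbit therefore spirals into the equilibrium and crosses the curve $X^nY=\alpha^n\beta$ infinitely often. Thus $\Lambda(R)=\alpha^n\beta$ for infinitely many $R$.
\end{proof}

\end{document}
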